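\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\Proof}{\noindent{\it Proof.} }
\newcommand{\QED}{\hfill $\blacksquare$\medskip}

\begin{document}
\title[The sharp constant in sparsification of vectors]
{Matricial trees and the sharp constant in spectral sparsification of vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best asymptotic accuracy with which every sum of $Mn$ positive
rank-one matrices of order $n$ can be approximated by a weighted sum of $dn$ of
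its terms, for all $1<d<M\leq\infty$. For $M=\infty$ it is the twice-Ramanujan
number $(\sqrt d+1)^2/(\sqrt d-1)^2$. Thus the theorem of Batson, Spielman and
Srivastava on vectors is sharp for every $d$, which answers a question of
Srivastava and Trevisan. For finite $M$ it is a strictly smaller explicit
number, and we prove the corresponding improvement of that theorem in every
dimension. The lower bound holds for explicit sparse $0$--$1$ vectors and comes
from a matricial continued fraction. The upper bound comes from a two-sided
version of the method of interlacing polynomials.
\end{abstract}
\maketitle

\section{Introduction}

Batson, Spielman and Srivastava [2] proved that a sum of positive rank-one
matrices of order $n$ can always be approximated by a weighted sum of $O(n)$ of
its terms. Given $v_1,\ldots,v_m\in{\mathbb R}^n$ and weights
$s\in[0,\infty)^m$, write
$$
W=\sum_{i=1}^m v_iv_i^T,\qquad W(s)=\sum_{i=1}^m s_iv_iv_i^T .
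$$
Their theorem says that for each $d>1$ there is an $s$ with at most
$\lceil dn\rceil$ non-zero entries for which
\begin{equation}\label{sparse}
W\preceq W(s)\preceq \kappa W
\end{equation}
holds with $\kappa$ equal to the {\it twice-Ramanujan number}
$$
\kappa_*(d,\infty):=\left(\frac{\sqrt d+1}{\sqrt d-1}\right)^2
=1+\frac{4}{\sqrt d}+O\left(\frac1d\right).
$$
Spectral sparsifiers of graphs are obtained by taking for the $v_i$ the signed
incidence vectors of the edges.

Our first motivation is the question whether this number can be lowered.
Srivastava and Trevisan [15] showed that it cannot in an online game, where an
adversary supplies new vectors after each choice. They left open whether the
original problem, with a fixed family of vectors, is equally hard or strictly
easier. The best lower bounds for a fixed family known to us are those for
graphs [15,3]. In the present normalization they give
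$\kappa\geq 1+(2\sqrt2-o(1))/\sqrt d$ as $d\to\infty$, which leaves a factor of
two in the number of vectors.

The second motivation is that $\kappa_*(d,\infty)$ takes no account of the size
$m$ of the family, although it should be easier to keep one half of the terms
than to keep a tiny fraction of them. The method of interlacing polynomials [9]
does give bounds which improve for small $m$, see [10,14,17]. However, they
concern one end of the spectrum, whereas (\ref{sparse}) requires both ends for
the same choice of vectors.

The main result of this paper answers both questions. Let $\kappa(n,N,m)$ be the
infimum of those $\kappa\geq1$ for which every family of $m$ vectors in
${\mathbb R}^n$ admits weights with at most $N$ non-zero entries satisfying
(\ref{sparse}). For $1<d<M<\infty$, put
\begin{equation}\label{kstar}
\kappa_*(d,M)=
\begin{cases}
\displaystyle\left(\frac{\sqrt{d(M-1)}+\sqrt{M-d}}
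{\sqrt{d(M-1)}-\sqrt{M-d}}\right)^2 & \text{if } M\geq d+1,\\[4mm]
\displaystyle\left(\frac{M}{\sqrt{d(M-1)}-\sqrt{M-d}}\right)^2
& \text{if } M\leq d+1.
\end{cases}
\end{equation}
This function increases strictly to $\kappa_*(d,\infty)$ as $M\to\infty$. We
prove that
$$
\kappa(n,N,m)\leq\kappa_*(N/n,m/n)\qquad\text{whenever } n<N<m,
$$
and that
$$
\kappa(n,N,m)\longrightarrow\kappa_*(d,M)\qquad\text{if }
n\to\infty,\quad \frac Nn\to d>1,\quad \frac mn\to M\in(d,\infty].
$$
The number $\kappa_*(d,M)$ is the ratio of the endpoints of the support of
Wachter's law [16], which describes the compression of a projection to a random
subspace.

The lower bound is based on an idea from Lenczewski's work on matricially free
random variables [7]. In that work, a matrix whose entries have unequal
variances is modelled on a tree of words in which consecutive pairs of indices
match as in matrix multiplication. The single K-transform of the homogeneous
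case is replaced by an array $(K_{i,j})$ of branched continued fractions, and
the distribution is recovered by taking a trace. This suits our problem, since
arbitrary weights destroy any symmetry which the vectors may have had. We attach
such an array to each of the two inequalities in (\ref{sparse}), and we follow
the traces of its approximants as their depth grows. The use of trees for bounds
of this type goes back to Alon and Boppana [12], see also [4] for hypergraphs
and [15] for weighted graphs.

The upper bound uses averaged characteristic polynomials in the manner of
Marcus, Spielman and Srivastava [9,10], together with the observation from [2]
that the weight of a chosen vector can reconcile two barriers. The additional
step is to move the weights of all remaining vectors to a critical point before
each choice. At such a point, what is lost at one barrier is exactly what is
gained at the other.

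In Section 2 we define matricial trees and the arrays attached to them. In
Section 3 we estimate the traces of these arrays and deduce a lower bound for
$\kappa$. Explicit families to which it applies are constructed in Section 4.
Section 5 contains the two-sided interlacing theorem, and in Section 6 we derive
from it the upper bound. The limit theorem and its consequences are given in
Section 7.

\section{Matricial trees}

In this Section we associate an array of numbers with a non-negative quadratic
form carried by a bipartite graph.

Let ${\mathcal G}$ be a simple bipartite graph with parts $I$ and $J$, where
$|I|=m$ and $|J|=n$. We assume that all $i\in I$ have degree $k\geq2$ and all
$j\in J$ have degree $D$, so that there are $mk=nD$ edges. Adjacency is denoted
by $i\sim j$. The {\it incidence vectors} of ${\mathcal G}$ are
$$
v_i=\sum_{j\sim i}e_j\in{\mathbb R}^J,\qquad i\in I,
$$
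where $(e_j)$ is the canonical basis. Fix real numbers $(\sigma_i)_{i\in I}$ of
arbitrary signs.

\begin{Definition}
{\rm Let $j\in J$. By the {\it matricial tree} ${\mathbb T}_j$ we understand the
set of words
$$
(x_r,x_{r-1})(x_{r-1},x_{r-2})\ldots(x_1,x_0),\qquad r\geq0,
$$
in which $x_0=j$, each letter is a pair of adjacent vertices, and consecutive
letters are different edges of ${\mathcal G}$. Such a word has {\it length} $r$
and {\it label} $x_r$. The root is the empty word, and the father of any other
word is obtained by deleting its leftmost letter. For $i\sim j$, the
{\it branch} ${\mathbb T}_{i,j}$ consists of the root and of the words which end
with $(i,j)$.}
\end{Definition}

These conditions are the matricial and freeness properties of [7, Section 2],
with letters compared as unordered pairs. Words of even length have labels in
$J$ and words of odd length have labels in $I$.

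Let $f$ be a finitely supported real function on the words of even length of
${\mathbb T}_j$, or of one of its branches. Its {\it energy} is
$$
\sum_{w}\sigma_{{\rm label}(w)}\Big(\sum_{w'}f(w')\Big)^2,
$$
where $w$ runs over the words of odd length of the tree or branch, and $w'$ runs
over the father and the sons of $w$.

\begin{Definition}
{\rm For $i\sim j$ and $r\geq0$, let $K^{(r)}_{i,j}$ be the infimum of the
energies of those functions on ${\mathbb T}_{i,j}$ which are equal to $1$ at the
root and vanish on words of length greater than $2r$. We also set
$$
K^{(r)}_j=\sum_{i\sim j}K^{(r)}_{i,j}.
$$}
\end{Definition}

\begin{Lemma}\label{positive}
Suppose that $\sum_i\sigma_iv_iv_i^T\succeq0$ and that ${\mathcal G}$ has girth
greater than $4R+2$, where $R$ is a positive integer. Then, for $0\leq r\leq R$,
all $K^{(r)}_{i,j}$ are finite and
$$
K^{(r)}_{i,j}\leq\sigma_i,\qquad K^{(r)}_j\geq0 .
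$$
\end{Lemma}
\Proof
The indicator of the root has energy $\sigma_i$ on ${\mathbb T}_{i,j}$, which
gives the first inequality.

By the assumption on the girth, two different words of ${\mathbb T}_j$ whose
lengths add up to at most $4R+2$ have different labels. Hence a function $f$ on
the even words of length at most $2R$ can be transferred, by means of labels, to
a vector $\tilde f\in{\mathbb R}^J$ which vanishes at all other vertices. Every
$i$ adjacent to the support of $\tilde f$ is the label of exactly one word of
length at most $2R+1$. Moreover, $\tilde f({\rm label}(w'))=f(w')$ for all even
words $w'$ of length at most $2R+2$. It follows that the energy of $f$ equals
$\sum_i\sigma_i\langle v_i,\tilde f\rangle^2\geq0$.

This energy is the sum of the energies on the branches, which have only the root
in common. Minimizing on each branch separately, we get $K^{(r)}_j\geq0$. In
particular, none of the infima is $-\infty$.
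\QED

\begin{Lemma}\label{recursion}
Under the assumptions of Lemma \ref{positive}, let $0\leq r<R$ and $i\sim j$.
For any real numbers $y_{j'}$ it holds that
\begin{equation}\label{rec}
K^{(r+1)}_{i,j}\leq\sigma_i\Big(1+\sum_{j'}y_{j'}\Big)^2
+\sum_{j'}y_{j'}^2\big(K^{(r)}_{j'}-K^{(r)}_{i,j'}\big),
\end{equation}
where $j'$ runs over the neighbours of $i$ other than $j$.
\end{Lemma}
\Proof
The word $(j',i)(i,j)$ and its descendants form a copy of the union of the
branches ${\mathbb T}_{i',j'}$, where $i'\sim j'$ and $i'\neq i$. On each of
them take $y_{j'}$ times a function admissible in the definition of
$K^{(r)}_{i',j'}$. Together with the value $1$ at the root, this gives a
function admissible for $K^{(r+1)}_{i,j}$. The word $(i,j)$ contributes the
first term of (\ref{rec}) to its energy. The infimum of the remaining
contributions is the second term.
\QED

\begin{Remark}
{\rm If all $\sigma_i$ are positive, the best choice of the $y_{j'}$ turns
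(\ref{rec}) into the recursion
$$
K^{(r+1)}_{i,j}=\cfrac{\sigma_i}{1+\displaystyle\sum_{j'\sim i,\;j'\neq j}
\cfrac{\sigma_i}{\sum_{i'\sim j',\;i'\neq i}K^{(r)}_{i',j'}}}\;.
$$
Thus the $K^{(r)}_{i,j}$ are the counterparts of the approximants of the
continued fractions in [7, Lemma 7.1]. We use the variational definition since
our $\sigma_i$ will have both signs.}
\end{Remark}

\section{Traces and the lower bound}

In this Section we sum the recursion over the whole array. For that purpose we
need an expansion property of ${\mathcal G}$.

Let $B:{\mathbb R}^J\to{\mathbb R}^I$ be given by $(Bf)(i)=\sum_{j\sim i}f(j)$.
We say that ${\mathcal G}$ is {\it $\gamma$-expanding} if
$\|Bf\|_2\leq\gamma\sqrt{kD}\,\|f\|_2$ for all $f$ of mean zero. Denote the mean
of a function on $I$ or on $J$ by ${\rm tr}$, as it is the normalized trace of
the corresponding diagonal matrix. Since $\sqrt{kD}\sqrt{mn}=mk$, a
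$\gamma$-expanding graph satisfies
\begin{equation}\label{mixing}
\frac1{mk}\sum_{i\sim j}g(i)f(j)\leq
{\rm tr}(g)\,{\rm tr}(f)+\gamma\|g\|_\infty\|f\|_\infty ,
\end{equation}
where the sum is taken over all edges.

\begin{Proposition}\label{trace}
Let ${\mathcal G}$ be $\gamma$-expanding, of girth greater than $4R+2$. Suppose
that $\sum_i\sigma_iv_iv_i^T\succeq0$ and that $\sum_{i\sim j}|\sigma_i|\leq cD$
for each $j$. If $\theta\in{\mathbb R}^I$ satisfies ${\rm tr}(\theta^2)\leq n/m$
and $\|\theta\|_\infty^2\leq\vartheta$, then
$$
{\rm tr}\big(\sigma(1-\theta)^2\big)\geq-c\eta,
$$
where
\begin{equation}\label{eta}
\eta=\frac1R+\frac{1+2\vartheta}{k-1}+\frac{2m}{n}\gamma\vartheta .
\end{equation}
\end{Proposition}
\Proof
For $0\leq r\leq R$, put
$$
t_r=\frac1{nD}\sum_{j\in J}K^{(r)}_j=\frac1{mk}\sum_{i\sim j}K^{(r)}_{i,j}.
$$
Fix $j$. By Lemma \ref{positive}, the positive parts of the $K^{(r)}_{i,j}$ add
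up to at most $cD$, and their sum is at least that of the negative parts.
Therefore
\begin{equation}\label{bounds}
0\leq K^{(r)}_j\leq cD,\qquad \sum_{i:\,i\sim j}|K^{(r)}_{i,j}|\leq2cD,\qquad
0\leq t_r\leq c .
\end{equation}
Take $y_{j'}=-\theta_i/(k-1)$ in (\ref{rec}) and average over the edges $(i,j)$.
Each edge $(i,j')$ appears $k-1$ times on the right-hand side. Writing
$\Delta={\rm tr}(\sigma(1-\theta)^2)$, we obtain
$$
t_{r+1}\leq\Delta+\frac1{k-1}\cdot\frac1{mk}\sum_{i\sim j}
\theta_i^2\big(K^{(r)}_j-K^{(r)}_{i,j}\big).
$$
By (\ref{mixing}) and (\ref{bounds}), this gives
$$
t_{r+1}\leq\Delta+\frac{{\rm tr}(\theta^2)Dt_r+\gamma\vartheta cD+2c\vartheta}{k-1}.
$$
Now ${\rm tr}(\theta^2)D\leq k$ and $D/(k-1)\leq2m/n$, and thus
$$
t_{r+1}\leq t_r+\Delta+c\left(\eta-\frac1R\right).
$$
It remains to add these inequalities for $0\leq r<R$ and to use $t_R\geq0$ and
$t_0\leq c$.
\QED

The constant (\ref{kstar}) is most conveniently expressed by two angles. For
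$n<N<m$, define $0<\psi<\varphi<\pi/2$ by
\begin{equation}\label{angles}
\sin^2\varphi=\frac Nm,\qquad \sin^2\psi=\frac nm,
\end{equation}
and set
\begin{equation}\label{lambda}
\lambda_-=\sin^2(\varphi-\psi),\qquad
\lambda_+=\sin^2\big(\min\{\varphi+\psi,\pi/2\}\big).
\end{equation}
Note that $\varphi+\psi\leq\pi/2$ if and only if $N+n\leq m$. The addition
formula for the sine gives
$$
\lambda_+/\lambda_-=\kappa_*(N/n,m/n).
$$

\begin{Theorem}\label{lower}
Let ${\mathcal G}$ be $\gamma$-expanding, of girth greater than $4R+2$, and let
$n<N<m$. If its incidence vectors satisfy (\ref{sparse}) for some
$s\in[0,\infty)^I$ with at most $N$ non-zero entries, then
$$
\frac1\kappa\leq\frac{\lambda_-}{\lambda_+}+\frac{4\eta}{1-n/m},
$$
where $\eta$ is given by (\ref{eta}) with $\vartheta=n/\min\{N,m-N\}$.
\end{Theorem}
\Proof
Choose a set $S\subset I$ of $N$ elements which contains the support of $s$, and
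let $\bar s=N^{-1}\sum_is_i$. Comparing diagonal entries in (\ref{sparse}), we
see that $\kappa\geq1$ and $\sum_{i\sim j}s_i\leq\kappa D$ for each $j$. Hence
Proposition \ref{trace} applies with $c=2\kappa$ both to $\sigma=s-1$ and to
$\sigma=\kappa-s$.

For $\chi\in[\varphi-\psi,\varphi+\psi]$, consider the point
$$
z=(z_0,z_1)=\cos(\chi-\varphi)\,(\cos\chi,\sin\chi).
$$
Its distance from $(\cos\varphi,\sin\varphi)$ is
$|\sin(\chi-\varphi)|\leq\sin\psi$, and $|z|^2\geq\cos^2\psi=1-n/m$. Put
$$
\theta_i=1-\frac{z_1}{\sin\varphi}\quad(i\in S),\qquad
\theta_i=1-\frac{z_0}{\cos\varphi}\quad(i\notin S).
$$
Then
$$
{\rm tr}(\theta^2)=(\sin\varphi-z_1)^2+(\cos\varphi-z_0)^2\leq\frac nm,
$$
which also implies $\|\theta\|_\infty^2\leq\vartheta$. Moreover,
$$
{\rm tr}\big((1-\theta)^2\big)=|z|^2,\qquad
{\rm tr}\big(s(1-\theta)^2\big)=\bar s\,|z|^2\sin^2\chi .
$$
Use $\chi=\varphi-\psi$ for $\sigma=s-1$, and $\chi=\min\{\varphi+\psi,\pi/2\}$
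for $\sigma=\kappa-s$. With $\eta'=2\eta/(1-n/m)$, Proposition \ref{trace} gives
$$
\bar s\lambda_--1\geq-\kappa\eta',\qquad \kappa-\bar s\lambda_+\geq-\kappa\eta'.
$$
Eliminating $\bar s$, we arrive at
$1/\kappa\leq(1+\eta')\lambda_-/\lambda_++\eta'\leq\lambda_-/\lambda_++2\eta'$.
\QED

\section{Explicit families}

In this Section we construct graphs with a prescribed ratio $m/n$ for which the
error $\eta$ is as small as we wish.

We use the following theorem of Lubotzky, Phillips and Sarnak [8]. Let $p$ and
$q$ be primes congruent to $1$ modulo $4$, where $p$ is a square modulo $q$ and
$q$ is sufficiently large in terms of $p$. Then the group
$\Gamma={\rm PSL}_2({\mathbb F}_q)$, of order $q(q^2-1)/2$, contains an explicit
set $\Sigma=\{g_1^{\pm1},\ldots,g_{(p+1)/2}^{\pm1}\}$ of $p+1$ elements such
that
\begin{enumerate}
\item no non-empty reduced word in $\Sigma$ of length less than $2\log_pq$ is
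equal to the unit of $\Gamma$,
\item the operator $f\mapsto\sum_{g\in\Sigma}f(\,\cdot\,g)$ has norm at most
$2\sqrt p$ on the functions of mean zero on $\Gamma$.
\end{enumerate}
By quadratic reciprocity, for a given $p\equiv1\pmod4$ we can take any
sufficiently large prime $q\equiv1\pmod{4p}$.

\begin{Definition}
{\rm Let $m_0>n_0$ be positive integers and let
$\nu:[m_0]\times[n_0]\to[m_0n_0]$ be a bijection, where $[r]=\{1,\ldots,r\}$.
The graph ${\mathcal G}_{p,q}$ has parts $I=\Gamma\times[m_0]$ and
$J=\Gamma\times[n_0]$. The vertex $(x,a)\in I$ is joined to
$$
\big(x\,g_1^{\nu(a,b)}\,g\,g_1^{-\nu(a,b)},\;b\big)\in J
$$
for all $b\in[n_0]$ and all $g\in\Sigma_0:=\Sigma\setminus\{g_1,g_1^{-1}\}$.}
\end{Definition}

\begin{Proposition}\label{graphs}
The graph ${\mathcal G}_{p,q}$ has degrees $k=n_0(p-1)$ and $D=m_0(p-1)$. Its
girth is at least $2\log_pq/(2m_0n_0+1)$, and it is $\gamma$-expanding with
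$\gamma=2/(\sqrt p-1)$.
\end{Proposition}
\Proof
The degrees are clear. A cycle of length $L$, where a double edge counts as a
cycle of length $2$, gives a product of $L$ factors
$g_1^{\nu}g^{\pm1}g_1^{-\nu}$, with alternating signs, equal to the unit. If two
consecutive factors have different $\nu$, a non-zero power of $g_1$ remains
between their middle letters. If they have the same $\nu$, then they have the
same $(a,b)$, and so they have different $g$, since they come from different
edges with a common vertex. In neither case do the middle letters cancel. The
reduced form of the product is therefore non-empty, and its length is at most
$(2m_0n_0+1)L$. Property (1) gives the bound on the girth. In particular, the
graph is simple for large $q$.

The operator $B$ is an $m_0\times n_0$ array of blocks, each of which is
conjugate, by a translation, to $f\mapsto\sum_{g\in\Sigma_0}f(\,\cdot\,g)$. A
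function of mean zero on $J$ is an orthogonal sum $f_1+f_2$, where $f_1$ has
mean zero and is constant on each $\Gamma\times\{b\}$, and $f_2$ has mean zero
on each $\Gamma\times\{b\}$. Then $Bf_1=0$, whereas property (2) gives
$$
\|Bf_2\|_2\leq\sqrt{m_0n_0}\,(2\sqrt p+2)\|f_2\|_2
=\frac{2}{\sqrt p-1}\sqrt{kD}\,\|f_2\|_2 ,
$$
which completes the proof.
\QED

\section{Two-sided interlacing}

In this Section $v_1,\ldots,v_m\in{\mathbb R}^n$ are arbitrary. We show that
both extreme roots of an averaged characteristic polynomial can be matched by a
single weighted subfamily.

We need two classical facts. Let ${\mathbb C}_-=\{w:{\rm Im}\,w\leq0\}$. The
{\it polarization of order $r$} of a polynomial $\sum_{j=0}^rc_jw^j$, where
$c_r$ may vanish, is
$$
\sum_{j=0}^rc_j\binom rj^{-1}E_j(w_1,\ldots,w_r),
$$
with $E_j$ denoting the elementary symmetric polynomials. By the
Grace--Walsh--Szeg\H{o} theorem [13, Section 3.4], if a polynomial has no zeros
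in ${\mathbb C}_-$, then its polarization has no zeros in ${\mathbb C}_-^r$.

Next, let $G(x,w_1,\ldots,w_r)$ be a real polynomial of total degree $n$, monic
of degree $n$ in $x$, whose roots in $x$ are real for all $w\in{\mathbb R}^r$.
Then its largest root is a convex function of $w$ and its smallest root is a
concave function of $w$. This is G{\aa}rding's convexity theorem [5] for the
homogenization of $G$, which is hyperbolic in the direction of $x$.

\begin{Definition}
{\rm Let $A$ be a real symmetric matrix of order $n$, let $s\in[0,\infty)^m$ and
let $0\leq N\leq m$. The {\it averaged polynomial} of these data is
$$
P_s(x)=\binom mN^{-1}\sum_{S\subset[m],\;|S|=N}
\det\Big(x-A-\sum_{i\in S}s_iv_iv_i^T\Big).
$$}
\end{Definition}

The fact that $P_s$ has real roots is known in greater generality, cf.\ [1]. We
include a proof in the form needed below.

\begin{Lemma}\label{stable}
Let $y\in{\mathbb R}^n$ and suppose that at most $r$ of the vectors $s_iv_i$ are
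non-zero. If ${\rm Im}\,x>0$ and $t\in{\mathbb C}_-$, then the polarization of
order $r$ of
$$
w\longmapsto\det\big(x-A-tyy^T-wW(s)\big)
$$
has no zeros in ${\mathbb C}_-^r$. For $t=0$ and $r=m$, its value at a point
with $N$ ones and $m-N$ zeros is $P_s(x)$. In particular, $P_s$ has real roots.
\end{Lemma}
\Proof
The degree in $w$ is at most ${\rm rank}\,W(s)\leq r$. For $w\in{\mathbb C}_-$
the matrix under the determinant has positive definite imaginary part and thus
is invertible. This proves the first assertion.

Write $\det(x-A-wW(s))=\sum_jc_j(x)w^j$. The polynomial
$\det(x-A-\sum_iz_is_iv_iv_i^T)$ is affine in each $z_i$, and a given set of $j$
indices is contained in the proportion $\binom Nj/\binom mj$ of all sets $S$.
Hence
\begin{equation}\label{coeff}
P_s(x)=\sum_{j=0}^N\binom Nj\binom mj^{-1}c_j(x),
\end{equation}
which is the stated value of the polarization.
\QED

We now give two ways of reducing the number of vectors. The first one removes a
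vector which contributes nothing.

\begin{Lemma}\label{delete}
Suppose that $s_mv_m=0$, that $N\leq m-1$, and that the roots of $P_s$ lie in an
interval $(l,u)$. Then the same is true for the averaged polynomial of
$v_1,\ldots,v_{m-1}$ with the weights $(1-1/m)s_i$ and with the same $A$ and
$N$.
\end{Lemma}
\Proof
Apply Lemma \ref{stable} with $r=m-1$ and $t=0$, setting $N$ variables equal to
$w$ and the others equal to zero. It shows that
$$
F(x,w)=\sum_{j=0}^N\binom Nj\binom{m-1}j^{-1}c_j(x)w^j
$$
does not vanish for ${\rm Im}\,x>0$ and $w\in{\mathbb C}_-$. Let
$G(x,w_1,\ldots,w_m)$ be the polarization of $F$ of order $m$. For real
$w_1,\ldots,w_m$ its roots in $x$ are real. Since $c_0$ is monic of degree $n$
and $\deg c_j\leq n-j$, G{\aa}rding's theorem applies to $G$.

By (\ref{coeff}), $G$ equals $P_s$ at $(1,\ldots,1,0)$ and at all permutations
of this point. Their barycenter has all coordinates equal to $1-1/m$, so the
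roots of $F(x,1-1/m)$ lie in $(l,u)$. Again by (\ref{coeff}), this is the
averaged polynomial in question.
\QED

The second way is to select a vector and to fix its weight. For
$1\leq N\leq m-1$ and $i\in[m]$, let $P_{s,i}(x,t)$ be the averaged polynomial
of the vectors other than $v_i$, with their weights unchanged, in which $A$ is
replaced by $A+tv_iv_i^T$ and $N$ by $N-1$. It is affine in $t$, and
$P_{s,i}(x,s_i)$ is the average over the sets $S$ which contain $i$. Therefore
\begin{equation}\label{average}
P_s(x)=\frac1m\sum_{i=1}^mP_{s,i}(x,s_i),\qquad
\frac{\partial P_s(x)}{\partial s_i}
=\frac Nm\,\frac{\partial P_{s,i}(x,t)}{\partial t}.
\end{equation}

\begin{Lemma}\label{select}
Suppose that $1\leq N\leq m-1$, that $v_i\neq0$, and that the roots of $P_s$ lie
in $(l,u)$. Consider the affine functions
$$
U_i(t)=\frac{P_{s,i}(u,t)}{P_s(u)},\qquad L_i(t)=\frac{P_{s,i}(l,t)}{P_s(l)}.
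$$
Then
\begin{enumerate}
\item $U_i(0)>0$ and $U_i$ is strictly decreasing,
\item if $t\geq0$, $U_i(t)>0$ and $L_i(t)>0$, then the roots of
$P_{s,i}(\,\cdot\,,t)$ lie in $(l,u)$.
\end{enumerate}
\end{Lemma}
\Proof
Take the polarization of order $m-1$ of
$$
w\longmapsto\det\Big(x-A-tv_iv_i^T-w\sum_{i'\neq i}s_{i'}v_{i'}v_{i'}^T\Big).
$$
Set one variable equal to $w$, $N-1$ variables equal to one and the others equal
to zero, and call the result $Z(x,t,w)$. It is affine in $t$ and in $w$, so we
can write
$$
Z(x,t,0)=H(x)-tH_1(x),\qquad Z(x,0,w)=H(x)-wH_2(x).
$$
Here $H$ is monic of degree $n$, with real roots $h_1\leq\ldots\leq h_n$. The
polynomials $H_1,H_2$ have degree at most $n-1$, and the coefficient of
$x^{n-1}$ in $H_1$ is $\|v_i\|^2$. Moreover, $H-H_2$ is the average over the
sets $S$ which do not contain $i$. Thus
\begin{equation}\label{HH}
P_{s,i}(\,\cdot\,,t)=H-tH_1,\qquad
P_s=H-\frac Nms_iH_1-\Big(1-\frac Nm\Big)H_2 .
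\end{equation}

Let ${\rm Im}\,x>0$. By Lemma \ref{stable}, neither $H_1(x)/H(x)$ nor
$H_2(x)/H(x)$ is the reciprocal of a non-zero point of ${\mathbb C}_-$, so both
have non-positive imaginary parts. These real rational functions vanish at
infinity, and hence each of them is of the form $\sum_r\mu_r/(x-h_r)$ with
$\mu_r\geq0$. Consequently, for any $a,b\geq0$ there is $z\in{\mathbb R}^n$ such
that
\begin{align*}
H(x)-aH_1(x)-bH_2(x)&=H(x)\Big(1-\sum_r\frac{z_r^2}{x-h_r}\Big)\\
&=\det\big(x-{\rm diag}(h_1,\ldots,h_n)-zz^T\big).
\end{align*}
The roots $x_1\leq\ldots\leq x_n$ of such a polynomial satisfy
\begin{equation}\label{interlace}
h_1\leq x_1\leq h_2\leq x_2\leq\ldots\leq h_n\leq x_n .
\end{equation}

Applying (\ref{interlace}) to $P_s$, we get $h_n<u$ and, if $n\geq2$, also
$h_2>l$. The first inequality gives $H(u)>0$ and $H_1(u)>0$, which proves (1).
Applying (\ref{interlace}) to $P_{s,i}(\,\cdot\,,t)$ with $t\geq0$, we see that
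it has at most one root in $[u,\infty)$ and at most one root in $(-\infty,l]$,
counted with multiplicity. The first possibility would give $U_i(t)\leq0$ and
the second would give $L_i(t)\leq0$, which proves (2).
\QED

\begin{Theorem}\label{twosided}
If the roots of $P_s$ lie in a bounded interval $(l,u)$, then there is
$s'\in[0,\infty)^m$ with at most $N$ non-zero entries such that all eigenvalues
of $A+W(s')$ lie in $(l,u)$.
\end{Theorem}
\Proof
We use induction on $m$, for all $A$ and $N$ at once. If $N=0$ or $N=m$, then
$P_s$ is the characteristic polynomial of $A$ or of $A+W(s)$, and there is
nothing to prove. Let $1\leq N\leq m-1$, and let $\Omega$ be the non-empty set
of all $s\in[0,\infty)^m$ for which the roots of $P_s$ lie in $(l,u)$.

If $s_iv_i=0$ for some $s\in\Omega$ and some $i$, we apply Lemma \ref{delete}
and the inductive assumption. We can therefore assume that all $v_i$ are
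non-zero and that $\Omega\subset(0,\infty)^m$. By Lemma \ref{stable} and the
continuity of roots, $\Omega$ is open in ${\mathbb R}^m$. It is also bounded,
since the sum of the roots of $P_s$ is
$$
{\rm Tr}(A)+\frac Nm\sum_is_i\|v_i\|^2 .
$$
The polynomial
$$
\Phi(s)=(-1)^nP_s(l)P_s(u)
$$
is positive on $\Omega$. It vanishes on the boundary of $\Omega$, where $l$ or
$u$ is a root of $P_s$. Hence it attains its maximum over $\overline\Omega$ at a
point of $\Omega$, which we again denote by $s$.

At this point $\partial\log\Phi/\partial s_i=0$ for all $i$. By the second
formula in (\ref{average}), this says that each function $U_i+L_i$ is constant.
By the first formula, the mean of these $m$ constants is $2$. Choose $i$ with
$U_i+L_i\geq2$. By Lemma \ref{select}(1), there is $t\geq0$ such that
$0<U_i(t)<2$, and then $L_i(t)>0$. By Lemma \ref{select}(2), the roots of
$P_{s,i}(\,\cdot\,,t)$ lie in $(l,u)$.

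Put $s_i'=t$. The inductive assumption, applied to the matrix $A+tv_iv_i^T$, the
other $m-1$ vectors and the number $N-1$, provides the remaining weights.
\QED

\section{Jacobi polynomials and the upper bound}

In this Section we apply Theorem \ref{twosided} with $A=0$ and with all weights
equal to one. If $W$ is the identity matrix, then $\det(x-wW)=(x-w)^n$, and
(\ref{coeff}) shows that the averaged polynomial is
$$
J_{n,N,m}(x)=\sum_{j=0}^n(-1)^j\binom nj\binom Nj\binom mj^{-1}x^{n-j}.
$$
It does not depend on the vectors, and it is a multiple of the Jacobi polynomial
$P_n^{(N-n,\,m-N-n)}(1-2x)$.

\begin{Theorem}\label{jacobi}
Suppose that $W$ is the identity matrix and $n\leq N\leq m$. Then there is
$s\in[0,\infty)^m$ with at most $N$ non-zero entries such that all eigenvalues
of $W(s)$ lie between the smallest and the largest root of $J_{n,N,m}$.
\end{Theorem}
\Proof
Apply Theorem \ref{twosided} to open intervals which shrink to the closed
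interval between these roots. We can give weight zero to the zero vectors. The
other weights stay bounded, since ${\rm Tr}(W(s))$ does, and any limit point has
the required properties.
\QED

\begin{Example}
{\rm The roots of $J_{2,2,3}$ are $1/3$ and $1$, which gives $\kappa=3$. This
value is needed for three vectors of equal length in ${\mathbb R}^2$ at mutual
angles $2\pi/3$.}
\end{Example}

Estimates like the following one are known, see [10,14]. We include a proof,
based on the barrier argument for derivatives from [11].

\begin{Lemma}\label{roots}
If $n<N<m$, then the roots of $J_{n,N,m}$ lie in $[\lambda_-,\lambda_+]$.
\end{Lemma}
\Proof
For a non-constant polynomial $f$ with real roots and for $w>0$, let $b_w(f)$ be
the unique point to the right of the roots of $f$ at which $f'/f=w$. We claim
that if $\deg f\geq2$, then
\begin{equation}\label{barrier}
b_w(f')\leq b_w(f)-1/w .
\end{equation}
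The real rational function $h=f/f'$ maps the upper half-plane into itself, so
$$
h(x)=\frac{x}{\deg f}+{\rm const}-\sum_r\frac{\mu_r}{x-\xi_r},\qquad\mu_r\geq0,
$$
where the $\xi_r$ are the roots of $f'$. To the right of these roots $h$ is
concave and $h'>0$. Put $b=b_w(f)$ and $c=b_w(f')$. Since $h'=1-hf''/f'$, we have
$$
h'(c)=1-wh(c)=w\big(h(b)-h(c)\big)\leq w\,h'(c)(b-c),
$$
which proves (\ref{barrier}).

Now take $f(x)=x^{m-n}(x-1)^n$ and allow, for the moment, any $1\leq N<m$, with
$\varphi,\psi$ defined by (\ref{angles}). Differentiating term by term, we get
$$
f^{(m-N)}(x)=\frac{m!}{N!}\,x^{N-n}J_{n,N,m}(x).
$$
By Rolle's theorem, the roots of $J_{n,N,m}$ lie in $[0,1]$. By (\ref{barrier}),
they are at most $b-(m-N)f(b)/f'(b)$ for any $b>1$. In terms of $\alpha=n/m$,
$\beta=N/m$ and $y=b-1+\alpha>\alpha$, this bound equals
$$
\beta y+\frac{\alpha(1-\alpha)(1-\beta)}{y}+\alpha(1-\beta)+\beta(1-\alpha).
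$$
If $\alpha+\beta<1$, the value $y=\sqrt{\alpha(1-\alpha)(1-\beta)/\beta}$ is
greater than $\alpha$ and gives the bound
\begin{equation}\label{top}
\Big(\sqrt{\beta(1-\alpha)}+\sqrt{\alpha(1-\beta)}\Big)^2=\sin^2(\varphi+\psi).
\end{equation}
If $\alpha+\beta\geq1$, then $\lambda_+=1$. In both cases the roots are at most
$\lambda_+$.

Finally, replacing each $S$ by its complement in the definition of the averaged
polynomial, we obtain
$$
J_{n,m-N,m}(x)=(-1)^nJ_{n,N,m}(1-x).
$$
If $N>n$, then (\ref{top}) applies with $m-N$ in place of $N$, that is, with
$\pi/2-\varphi$ in place of $\varphi$. Thus the roots of $J_{n,N,m}$ are at
least $1-\cos^2(\varphi-\psi)=\lambda_-$.
\QED

\begin{Theorem}\label{upper}
Let $n<N<m$. For any $v_1,\ldots,v_m\in{\mathbb R}^n$ there is
$s\in[0,\infty)^m$ with at most $N$ non-zero entries such that
$$
W\preceq W(s)\preceq\kappa_*(N/n,m/n)\,W .
$$
\end{Theorem}
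\Proof
For fixed $N$ and $m$, the ratio $\lambda_+/\lambda_-$ increases with $\psi$ and
thus with $n$. We can therefore pass to the span of the $v_i$ and assume that
$W$ is invertible. Apply Theorem \ref{jacobi} and Lemma \ref{roots} to the
vectors $W^{-1/2}v_i$, and divide the weights by $\lambda_-$.
\QED

\section{The limit theorem}

In this Section we combine the two bounds. Note that $\kappa_*$ is continuous on
the set $1<d<M\leq\infty$. Note also that $\kappa(n,N,m)$ is non-decreasing in
$n$ and in $m$, since we can append zero coordinates and zero vectors.

\begin{Theorem}\label{main}
Let $1<d<M\leq\infty$. If $n\to\infty$, $N/n\to d$ and $m/n\to M$, then
$$
\lim\kappa(n,N,m)=\kappa_*(d,M).
$$
\end{Theorem}
\Proof
Theorem \ref{upper} gives $\limsup\kappa(n,N,m)\leq\kappa_*(d,M)$.

For the opposite inequality, fix a rational number $M'=m_0/n_0\in(d,M)$ and a
prime $p\equiv1\pmod4$. Given a large $n$, let $q$ be the largest prime
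congruent to $1$ modulo $4p$ for which
$$
n':=n_0\,q(q^2-1)/2\leq n .
$$
By the prime number theorem for arithmetic progressions, $n'/n\to1$. The parts
of ${\mathcal G}_{p,q}$ have $m'=M'n'$ and $n'$ vertices, and $n'<N<m'\leq m$
for large $n$. In particular, $\kappa(n,N,m)\geq\kappa(n',N,m')$.

Apply Theorem \ref{lower} to ${\mathcal G}_{p,q}$. By Proposition \ref{graphs},
we can let $R\to\infty$ as $n\to\infty$. With $\vartheta=1/\min\{d,M'-d\}$, we
obtain
$$
\limsup\frac1{\kappa(n,N,m)}\leq\frac1{\kappa_*(d,M')}
+\frac{4M'}{M'-1}\left(\frac{1+2\vartheta}{p-2}
+\frac{4M'\vartheta}{\sqrt p-1}\right).
$$
It remains to let $p\to\infty$ and then $M'\to M$.
\QED

\begin{Corollary}\label{bss}
Let $d>1$ and $\kappa<(\sqrt d+1)^2/(\sqrt d-1)^2$. There exist integers $M,k$
and, for infinitely many $n$, explicit families of $Mn$ vectors in $\{0,1\}^n$,
each with $k$ ones, for which (\ref{sparse}) fails for all non-negative weights
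with at most $\lceil dn\rceil$ non-zero entries.
\end{Corollary}
\Proof
Choose an integer $M>d$ with $\kappa_*(d,M)>\kappa$, and take the incidence
vectors of ${\mathcal G}_{p,q}$ with $m_0=M$ and $n_0=1$. The estimate in the
last proof gives the assertion for a fixed large $p$ and all large admissible
$q$.
\QED

Thus the problem with a fixed family of vectors has the same asymptotic value as
the online game of [15], for every $d>1$. The same conclusion can be expressed
in terms of the number of vectors needed for a given accuracy.

\begin{Corollary}
For $0<\varepsilon<1$, let $N_\varepsilon(n)$ be the least $N$ such that every
finite family in ${\mathbb R}^n$ admits non-negative weights with at most $N$
non-zero entries for which
$(1-\varepsilon)W\preceq W(s)\preceq(1+\varepsilon)W$. Then
$$
\lim_{n\to\infty}\frac{N_\varepsilon(n)}{n}
=\frac{\big(1+\sqrt{1-\varepsilon^2}\big)^2}{\varepsilon^2}.
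$$
\end{Corollary}
\Proof
The right-hand side is the solution $d>1$ of the equation
$\kappa_*(d,\infty)=(1+\varepsilon)/(1-\varepsilon)$. The theorem of [2] gives
$N_\varepsilon(n)\leq\lceil dn\rceil$. Since $\kappa_*(\,\cdot\,,\infty)$ is
strictly decreasing, Theorem \ref{main} with $M=\infty$ gives
$N_\varepsilon(n)>d'n$ for any $d'\in(1,d)$ and all large $n$.
\QED

For small $\varepsilon$ this limit is asymptotic to $4/\varepsilon^2$. At the
other extreme, $\kappa_*(d,\infty)\sim16/(d-1)^2$ as $d\to1$. Hence the number
$n+O(n/\sqrt\kappa)$ of vectors in the ultrasparsifiers of [6] is of optimal
order for each fixed large $\kappa$.

\begin{Example}
{\rm If we keep one half of $4n$ vectors, then $\varphi=\pi/4$ and $\psi=\pi/6$.
The sharp constant is
$$
\kappa_*(2,4)=7+4\sqrt3\approx13.9,
$$
whereas the bound of [2] is $\kappa_*(2,\infty)=17+12\sqrt2\approx34.0$.}
\end{Example}

\begin{Remark}
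{\rm The lower bounds remain valid if one admits only families for which $W$ is
the identity matrix, as in [2]. Indeed, suppose that (\ref{sparse}) is solvable,
with given $N$ and $\kappa$, along a sequence of families which converges to a
family of non-zero vectors. Then the weights are bounded, and (\ref{sparse}) is
solvable for the limit family. We can therefore perturb the families of
Section 4 so that they span ${\mathbb R}^n$, and then multiply them by
$W^{-1/2}$.}
\end{Remark}

\begin{Remark}
{\rm Theorem \ref{upper} applies to the Laplacian of any weighted graph with
$n+1$ vertices and $m$ edges. However, the vectors of Section 4 are not edge
vectors of a graph, and we do not claim that $\kappa_*$ is optimal within that
smaller class. We also do not claim that the weights of Theorem \ref{twosided}
can be found in polynomial time.}
\end{Remark}

\end{document}
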